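\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\title[Determination of a rough time-dependent viscosity]{Determination of a Rough Time-Dependent Viscosity for the Navier--Stokes Equations from Partial Boundary Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Cs}{\mathcal C^\infty_{0,\sigma}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\allowdisplaybreaks

\begin{document}

\begin{abstract}
We study the recovery of the viscosity of an incompressible fluid from measurements of velocity and stress on a part of the boundary. For the nonstationary Navier--Stokes and Stokes systems in dimension $n\geq2$, we prove that data on an arbitrary open boundary patch determine a viscosity which depends on space and time and is only bounded, measurable and bounded away from zero. The same data also determine the inaccessible part of the boundary. The proof uses singular solutions built from harmonic multipoles and a time cutoff, together with an approximate unique continuation property that holds for measurable viscosities.

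\medskip
\noindent{\bf Keywords:} Inverse problems, Navier--Stokes equations, Partial data, Measurable coefficients, Singular solutions.

\medskip
\noindent{\bf Mathematics subject classification 2020:} 35R30, 35Q30, 76D07.
\end{abstract}

\maketitle

\section{Introduction}

Let $0<T<\infty$ and let $\Omega\subset\R^n$, $n\geq2$, be a bounded connected open set with Lipschitz boundary. We are concerned with the initial boundary value problem (IBVP)
\begin{equation}\label{NS}
\begin{cases}
\partial_tu+(u\cdot\nabla)u-\dv(\mu(x,t)Du)+\nabla\pi=0&\text{in }Q:=\Omega\times(0,T),\\
\dv u=0&\text{in }Q,\\
u=G&\text{on }\Sigma:=\partial\Omega\times(0,T),\\
u(x,0)=0&x\in\Omega.
\end{cases}
\end{equation}
Here $u$ is the velocity, $\pi$ is the pressure and $Du=\frac12(\nabla u+\nabla u^T)$. The customary factor $2$ is included in the viscosity $\mu$. Our only assumption on $\mu$ is that it is measurable and that, for some $c_0\in(0,1)$,
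\begin{equation}\label{ell}
c_0\leq\mu(x,t)\leq c_0^{-1}\quad\text{for a.e. }(x,t)\in Q.
\end{equation}
Given a nonempty open subset $S$ of $\partial\Omega$, the partial Dirichlet-to-Neumann map (DN map) is formally
\begin{equation}\label{DN}
\mathcal N_\mu:G\mapsto(\mu Du-\pi\Id)\nu|_{S\times(0,T)},
\end{equation}
where $\nu$ is the outward unit normal and $G$ vanishes on the rest of $\Sigma$. Thus the fluid is driven through $S$, it adheres to the remaining wall, and the force it exerts is recorded on $S$ only. We ask whether $\mathcal N_\mu$ determines $\mu$ in all of $Q$.

The question is the analogue for fluids of the Calder\'on problem with local data. The viscosity of a fluid changes with its temperature and composition. It therefore varies in time, and in a mixture it jumps across interfaces that may be very irregular. In addition, one can usually reach only a small part of the container.

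Earlier work on the determination of a viscosity from boundary data deals mainly with stationary flows, smooth coefficients and $S=\partial\Omega$. For $n=3$, uniqueness of a $\mathcal C^8$ viscosity was proved by Heck, Li and Wang \cite{HLW} for the Stokes system, and extended by Li and Wang \cite{LW} to the Navier--Stokes system. For $n=2$, it was proved by Imanuvilov and Yamamoto \cite{IY} in the class $\mathcal C^{10}$ and by Lai, Uhlmann and Wang \cite{LUW} in the class $\mathcal C^3$. The determination of boundary values needed in these results is treated in \cite{Liu}, and a class of discontinuous viscosities is studied in \cite{JWWY}. For nonstationary flows, \cite{FDJN} recovers a time-independent viscosity from interior observations, and \cite{KOZ} considers a geometric inverse problem on a Riemannian manifold. Obstacles in a fluid of known viscosity are identified in \cite{ACFKO,HUW}.

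Time-dependent principal coefficients are difficult already for scalar equations. For the heat equation, Feizmohammadi \cite{Fe} determines smooth ones from full data under a simplicity assumption. Choy and Kian \cite{CK} use an arbitrary patch $S$ to recover stably coefficients that depend on time and on the solution, but not on $x$. For \eqref{NS}, we know of no earlier uniqueness result for a general viscosity $\mu(x,t)$, even when it is smooth and $S=\partial\Omega$.

Section \ref{s2} contains the statements and a description of the method. In Section \ref{s3} we linearize the problem and pass from boundary data to sources outside $\Omega$. Section \ref{s4} moves these sources into $\Omega$, and Section \ref{s5} constructs the singular solutions. The two theorems are proved in Sections \ref{s6} and \ref{s7}. The letters $C,c$ stand for positive constants whose values may vary.

\section{Main results and discussion}\label{s2}

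We first give a meaning to \eqref{DN}. For an open set $O\subset\R^n$, let $\Cs(O)$ be the space of smooth divergence free fields with compact support in $O$, and let $V(O)$ be its closure in $H^1(\R^n)^n$. Let $J_S$ be the space of smooth fields on $\R^n\times[0,T]$ which are divergence free in $x$ and whose support meets $\partial\Omega\times[0,T]$ only in $S\times[0,T]$. We write $J_S^0$ and $J_S^T$ for the subspaces of fields vanishing at $t=0$ and at $t=T$ respectively. For $u\in L^2(0,T;H^1(\Omega)^n)$ we set
$$
\mathcal T_\mu(u)H=\int_Q\big(-u\cdot\partial_tH+\mu Du:DH+(u\cdot\nabla)u\cdot H\big)\,dxdt,\quad H\in J_S^T.
$$
For a classical solution of \eqref{NS}, this is the integral of $(\mu Du-\pi\Id)\nu\cdot H$ over $S\times(0,T)$. Hence $\mathcal T_\mu(u)$ is the weak form of the measured stress.

Let $G\in J_S^0$. We call $u$ a \emph{weak solution} of \eqref{NS} if $w=u-G$ lies in $L^2(0,T;V(\Omega))\cap L^\infty(0,T;L^2(\Omega)^n)$, if $\mathcal T_\mu(u)H=0$ for all $H\in J_S^T$ supported in $\Omega\times[0,T]$, and if for a.e. $t$
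\begin{equation}\label{EI}
\frac12\|w(t)\|^2_{L^2(\Omega)}+\int_0^t\!\!\int_\Omega\mu Du:Dw\leq-\int_0^t\!\!\int_\Omega\big(\partial_tG+(u\cdot\nabla)G\big)\cdot w.
\end{equation}
Weak solutions exist by the Galerkin method of Hopf \cite{Ho}: that method uses only the boundedness and coercivity of the viscous term, and $G$ contributes only a force and lower order terms. Since weak solutions need not be unique, we define $\mathcal N_\mu(G)$ as the set of the functionals $\mathcal T_\mu(u)$ given by all weak solutions. Our first result shows in particular that $\mu\mapsto\mathcal N_\mu$ is injective.

\begin{Thm}\label{t1}
Let $S\subset\partial\Omega$ be open and nonempty, and let $\mu_1,\mu_2$ be measurable functions satisfying \eqref{ell}. If
\begin{equation}\label{hyp}
\mathcal N_{\mu_1}(G)\cap\mathcal N_{\mu_2}(G)\neq\emptyset\quad\text{for all }G\in J_S^0,
\end{equation}
then $\mu_1=\mu_2$ almost everywhere in $Q$.
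\end{Thm}

In the second result the domain is also unknown. It may, for instance, be a container from which some fixed obstacles have been removed.

\begin{Thm}\label{t2}
Let $\Omega_1,\Omega_2\subset\R^n$ be bounded connected open sets with Lipschitz boundary. Let $B_*$ be an open ball centered on $\partial\Omega_1$ such that $\Omega_1\cap B_*=\Omega_2\cap B_*$, and put $S=\partial\Omega_1\cap B_*$. For $j=1,2$, let $\mu_j$ be measurable and satisfy \eqref{ell} on $\Omega_j\times(0,T)$. Assume that, for each $G$ lying in $J_S^0$ for both domains, the two problems have weak solutions $u_1,u_2$ such that $\mathcal T_{\mu_1}(u_1)H=\mathcal T_{\mu_2}(u_2)H$ for all $H$ lying in $J_S^T$ for both domains. Then $\Omega_1=\Omega_2$, and $\mu_1=\mu_2$ almost everywhere.
\end{Thm}

\begin{remark}
For each $G$, the hypotheses are used only for the small inputs $G/k$ with $k$ large. They enter only through the DN map \eqref{Lam} of the nonstationary Stokes system, so both theorems hold for that linear system as well.
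\end{remark}

Theorem \ref{t1} lifts three restrictions of \cite{HLW,IY,LUW,LW} together. The patch is arbitrary, the viscosity depends on time, and no regularity is required. Nothing is assumed about $\mu$ near the boundary, and $T$ can be as small as we like. This may be compared with recent announcements for the Calder\'on problem, where one patch suffices for smooth coefficients \cite{OA1}, but uniqueness fails for bounded measurable conductivities in dimension three even with full data \cite{OA2}. We use neither result. Our argument needs nonstationary measurements, so it does not settle the partial data problem for steady flows. We also do not prove a stability estimate.

The starting point is the construction of Choy and Kian \cite{CK}. After a linearization in the manner of Isakov \cite{Is}, they enlarge the domain through $S$ and probe the evolution equation with an \emph{elliptic} singular solution multiplied by a time cutoff. We apply this idea to the pressure, and use the fields $\varphi(t)\nabla p(x)$ with $p$ a harmonic multipole. As in Serrin's example \cite{Se}, the inertia of such a field is a gradient. We can therefore multiply the cutoff by $e^{\lambda t}$ at no cost, and a large $\lambda$ makes the remainder small, whatever the viscosity. This is why the construction gives information in the interior, and not only at the boundary.

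Two difficulties remain. First, the pole has to be moved inside $\Omega$, although unique continuation is not available for measurable coefficients. We prove that it holds up to errors $O(\lambda^{-\infty})$. Approximate three-ball inequalities of a related kind occur in homogenization \cite{KZ}, and our treatment of the pressure is inspired by \cite{Wo}. Second, a potential flow violates the no-slip condition. We make this defect negligible by taking multipoles of order comparable to $\log\lambda$, and we recover $\mu$ from this restricted range of orders by means of Bernstein polynomials. Singularities of high order were introduced in inverse problems by Alessandrini \cite{Al}. The passage from a local vanishing statement to a global one is in the spirit of \cite{DKSU}.

\section{Forward problem and linearization of the DN map}\label{s3}

We extend all viscosities by $1$ to $\R^n\times(0,T)$, write $\|\cdot\|_O$ for the norm of $L^2(O\times(0,T))$, and put $B_r=B(0,r)$. The divergence of a matrix field is taken row by row. Let
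$$
X(O)=\{u\in L^2(0,T;V(O)):\ \partial_tu\in L^2(0,T;V(O)^*),\ u(0)=0\}.
$$
By Lions' theorem \cite[Chapter 3, Theorem 4.1]{LM}, for $\lambda\geq0$ and $\ell\in L^2(0,T;V(O)^*)$ there is a unique $u\in X(O)$, depending continuously on $\ell$, such that for a.e. $t$
\begin{equation}\label{lin}
\langle\partial_tu,v\rangle+\int_O(\lambda u\cdot v+\mu Du:Dv)\,dx=\langle\ell,v\rangle,\quad v\in V(O).
\end{equation}
Suppose that $\ell=f+\dv F$ with $f,F\in L^2$, and that $\lambda\geq1$. Taking $v=u$ and using $\|\nabla u\|_O^2=2\|Du\|_O^2$, we get
\begin{equation}\label{en}
\lambda^{1/2}\|u\|_O+\|\nabla u\|_O\leq C(c_0)\big(\lambda^{-1/2}\|f\|_O+\|F\|_O\big).
\end{equation}

For $G\in J_S^0$, let $w_G\in X(\Omega)$ solve \eqref{lin} with $\lambda=0$ and $\ell=-\partial_tG+\dv(\mu DG)$. Then $u_G=G+w_G$ is the Stokes flow with boundary velocity $G$, and the linear DN map is given by
\begin{equation}\label{Lam}
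\langle\Lambda_\mu G,H\rangle=\int_Q(-u_G\cdot\partial_tH+\mu Du_G:DH)\,dxdt,\quad H\in J_S^T.
\end{equation}

\begin{prop}\label{plin}
Let $G\in J_S^0$ and, for $k\geq1$, let $u_k$ be any weak solution of \eqref{NS} with input $G/k$. Then $k\mathcal T_\mu(u_k)H\to\langle\Lambda_\mu G,H\rangle$ for all $H\in J_S^T$. In particular, \eqref{hyp} implies $\Lambda_{\mu_1}=\Lambda_{\mu_2}$.
\end{prop}

\begin{proof}
Put $w_k=ku_k-G$. By \eqref{EI} multiplied by $k^2$ and Gronwall's lemma, $(w_k)$ is bounded in $L^\infty(0,T;L^2)\cap L^2(0,T;V(\Omega))$. Hence $k(u_k\cdot\nabla)u_k=O(1/k)$ in $L^1(Q)$. Every weak limit point of $(w_k)$ therefore solves the linear problem defining $w_G$. By uniqueness $w_k\rightharpoonup w_G$, and we pass to the limit in $k\mathcal T_\mu(u_k)H$.
\end{proof}

From here to the end of Section \ref{s6}, we assume that $\Lambda_{\mu_1}=\Lambda_{\mu_2}$ and we write $m=\mu_1-\mu_2$. Choose an open ball $B_*$ centered on $S$ with $B_*\cap\partial\Omega\subset S$, and an open ball $U\subset B_*\setminus\overline\Omega$. Put $\Omega'=\Omega\cup B_*$ and $Q'=\Omega'\times(0,T)$. No regularity of $\partial\Omega'$ will be needed.

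For $f\in L^2(Q')^n$, let $\mathcal R_{j,\lambda}f\in X(\Omega')$ be the solution of \eqref{lin} with $\mu=\mu_j$ and $\ell=f$. The $L^2$ adjoint $\mathcal R_{j,\lambda}^*$ solves the backward problem with zero data at $t=T$. The change $t\mapsto T-t$, which preserves \eqref{ell}, turns it into an operator of the same type as $\mathcal R_{j,\lambda}$. Put $\mathcal D_\lambda=\mathcal R_{2,\lambda}-\mathcal R_{1,\lambda}$. Then $\mathcal D_\lambda f$ solves \eqref{lin} with $\mu=\mu_2$ and $\ell=-\dv(mD\mathcal R_{1,\lambda}f)$. Testing with $\mathcal R_{2,\lambda}^*g$ gives
\begin{equation}\label{id}
\int_{Q'}\mathcal D_\lambda f\cdot g=\int_{Q'}m\,D(\mathcal R_{1,\lambda}f):D(\mathcal R^*_{2,\lambda}g),\quad f,g\in L^2(Q')^n.
\end{equation}

\begin{prop}\label{pext}
For all $\lambda\geq0$ we have $1_U\mathcal D_\lambda1_U=0$.
\end{prop}

\begin{proof}
Since $\mathcal R_{j,\lambda}=e^{-\lambda t}\mathcal R_{j,0}e^{\lambda t}$, we may take $\lambda=0$. Let $f$ vanish outside $U\times(0,T)$ and put $u=\mathcal R_{1,0}f$. Finite sums of fields $\theta(t)v(x)$, with $\theta$ smooth, $\theta(0)=0$ and $v\in\Cs(\Omega')$, are dense in $X(\Omega')$. This follows by extending by zero to $t<0$ and mollifying in time with a one-sided kernel. Let $G_k\to u$ be such sums. They belong to $J_S^0$.

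Let $w_{j,k}\in X(\Omega)$ be the field $w_{G_k}$ for the viscosity $\mu_j$. Since $V(\Omega)\subset V(\Omega')$, the sources $-\partial_tG_k+\dv(\mu_jDG_k)$ converge in $L^2(0,T;V(\Omega)^*)$. For $j=1$ their limit is zero, because $f=0$ in $Q$. Thus $w_{1,k}\to0$ and $w_{2,k}\to w$ in $X(\Omega)$, for some $w$.

Take $H=\theta(t)v(x)$ with $\theta(T)=0$ and $v\in\Cs(\Omega')$. We let $k\to\infty$ in $\langle\Lambda_{\mu_2}G_k,H\rangle=\langle\Lambda_{\mu_1}G_k,H\rangle$. As $w=0$ and $\mu_1=\mu_2$ outside $Q$, we find
$$
\int_{Q'}\big(-(u+w)\cdot\partial_tH+\mu_2D(u+w):DH\big)=\int_{Q'}\big(-u\cdot\partial_tH+\mu_1Du:DH\big)=\int_{Q'}f\cdot H.
$$
Hence $u+w=\mathcal R_{2,0}f$, and $\mathcal D_0f=w$ vanishes in $U\times(0,T)$.
\end{proof}

\section{Approximate unique continuation for the linearized problem}\label{s4}

In this section we extend Proposition \ref{pext}, up to a small error, to the region connected to $U$ in which the two viscosities agree. We use three elementary facts.

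First, the operator $I_\lambda h(t)=\int_0^te^{-\lambda(t-s)}h(s)\,ds$ has norm at most $1/\lambda$ on $L^2(0,T)$. Second, for a symmetric matrix field $\sigma\in L^2(\R^n)$, the Fourier multiplier
$$
\Xi[\sigma]=\sigma-(\Delta^{-1}\dv\dv\sigma)\Id
$$
satisfies $\|\Xi[\sigma]\|_{L^2}\leq C\|\sigma\|_{L^2}$ and $\dv\dv\Xi[\sigma]=0$. Third, if a vector distribution $h$ annihilates $\Cs(O)$, then testing with $\Delta\psi-\nabla\dv\psi$ gives
\begin{equation}\label{harm}
\Delta h=\nabla\dv h\quad\text{in }O.
\end{equation}
In particular, such an $h$ is harmonic if it is divergence free.

Let $\mu$ satisfy \eqref{ell}. We say that $w\in L^2(0,T;H^1(O)^n)$ is a \emph{$\lambda$-solution in $O$} if $\dv w=0$ and $w-I_\lambda\dv(\mu Dw)$ annihilates $\Cs(O)$ for a.e. $t$. This is the local form of \eqref{lin} with zero source and zero initial value.

\begin{lem}\label{lcac}
If $w$ is a $\lambda$-solution in $B(y,2r)$ and $\lambda r^2\geq1$, then
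$$
\|\nabla w\|_{B(y,r)}\leq Cr^{-1}\|w\|_{B(y,2r)}+C(\lambda r^2)^{-1/2}\|\nabla w\|_{B(y,2r)},
$$
with $C=C(n,c_0)$.
\end{lem}

\begin{proof}
The constants below do not depend on $T$, so by parabolic scaling we may take $y=0$ and $r=1$. Put
$$
\sigma=1_{B_2}\mu Dw,\qquad\Xi=\Xi[\sigma],\qquad z=I_\lambda\dv\Xi.
$$
Then $\dv z=0$, and the norm of $z$ in $L^2(0,T;H^{-1}(\R^n))$ is at most $C\lambda^{-1}\|\sigma\|_{B_2}$. By \eqref{harm}, $h=w-z$ is harmonic in $B_2$ for a.e. $t$. Interior estimates give
\begin{equation}\label{hest}
\|\nabla h\|_{B_{3/2}}\leq C\big(\|w\|_{B_2}+\lambda^{-1}\|\sigma\|_{B_2}\big),
\end{equation}
and they show that $z=w-h\in L^2(0,T;H^1(B_{3/2}))$.

Let $\chi\in\mathcal C_0^\infty(B_{3/2})$ equal $1$ on $B_1$. Then $\chi z\in L^2(0,T;H^1)\cap H^1(0,T;H^{-1})$, so we may test $(\partial_t+\lambda)z=\dv\Xi$ with $\chi^2z$. Since $z(0)=0$ and $\Xi:\nabla z=\sigma:Dz$, we get
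$$
\lambda\|\chi z\|_{B_2}^2+\iint\chi^2\sigma:Dz\leq C\|\sigma\|_{B_2}\|\chi z\|_{B_2}.
$$
We insert $\sigma=\mu(Dz+Dh)$ on the left and apply Young's inequality. This gives
$$
\lambda\|\chi z\|_{B_2}^2+\|\chi Dz\|_{B_2}^2\leq C\|\nabla h\|^2_{B_{3/2}}+C\lambda^{-1}\|\sigma\|^2_{B_2}.
$$
The lemma follows from \eqref{hest} and Korn's inequality $\|\nabla z\|_{B_1}\leq C(\|Dz\|_{B_1}+\|z\|_{B_1})$.
\end{proof}

\begin{lem}\label{l3b}
Let $r>0$. There are $C,c,\tau_0>0$, depending only on $n,c_0,r$, such that every $\lambda$-solution in $B(y,5r)$ satisfies
$$
\|w\|_{B(y,2r)}\leq Ce^{\tau}\|w\|_{B(y,r)}+Ce^{-c\tau}\big(\|w\|_{B(y,5r)}+\|\nabla w\|_{B(y,5r)}\big)
$$
whenever $\tau_0\leq\tau\leq(\lambda r^2)^{1/4}$.
\end{lem}

\begin{proof}
Again let $y=0$ and $r=1$. We use the classical Carleman estimate for the Laplacian (see \cite[Section 3]{LL}). It states that, for $\phi=e^{-\beta|x|^2}$ with $\beta$ fixed and large, and for all large $\tau$,
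\begin{equation}\label{car}
\tau^{3/2}\|e^{\tau\phi}v\|_{L^2}\leq C\|e^{\tau\phi}\Delta v\|_{L^2},\quad v\in\mathcal C_0^\infty(B_4\setminus\overline{B_{1/4}}).
\end{equation}
Write $\phi_s=e^{-\beta s^2}$ and
$$
a=\|e^{\tau\phi}w\|_{B_5},\quad b=\|e^{\tau\phi}\nabla w\|_{B_5},\quad Z=e^{\tau\phi_3}\big(\|w\|_{B_5}+\|\nabla w\|_{B_5}\big).
$$
Cover $B_4$ by balls of radius $1/\tau$ whose doubles lie in $B_5$ and have bounded overlap. On each double, $e^{\tau\phi}$ varies by a bounded factor. Since $\lambda\tau^{-2}\geq\tau^2$, Lemma \ref{lcac} gives $b\leq C\tau a+C\tau^{-1}b+Z$. For large $\tau$ we deduce
\begin{equation}\label{ba}
b\leq C(\tau a+Z).
\end{equation}

Let $w_\varepsilon$ be the mollification of $w$ in $x$ at scale $\varepsilon=\tau^{-4/3}$. By \eqref{harm},
$$
\Delta w=I_\lambda(\Delta-\nabla\dv)\dv(\mu Dw).
$$
We put the three derivatives on the mollifier. As $\varepsilon\leq1/\tau$ and $\tau^4\leq\lambda$, we obtain
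$$
\|e^{\tau\phi}\Delta w_\varepsilon\|_{B_4}\leq C\lambda^{-1}\varepsilon^{-3}b\leq Cb,\qquad\|e^{\tau\phi}(w-w_\varepsilon)\|_{B_4}\leq C\varepsilon b.
$$
Take $\chi\in\mathcal C_0^\infty(B_4\setminus\overline{B_{1/4}})$ equal to $1$ on $B_3\setminus B_{1/2}$. Then
$$
\|e^{\tau\phi}[\Delta,\chi]w_\varepsilon\|_{B_4}\leq C\varepsilon^{-1}e^\tau\|w\|_{B_1}+CZ.
$$
We apply \eqref{car} to $\chi w_\varepsilon(\cdot,t)$, take the $L^2$ norm in time, and add the contributions of $B_{1/2}$ and $B_5\setminus B_3$ to $a$. The result is
$$
a\leq Ce^\tau\|w\|_{B_1}+CZ+C\tau^{-4/3}b.
$$
By \eqref{ba}, the last term is at most $C\tau^{-1/3}a+CZ$. Hence $a\leq Ce^\tau\|w\|_{B_1}+CZ$ for large $\tau$. Since $a\geq e^{\tau\phi_2}\|w\|_{B_2}$, the lemma holds with $c=\phi_2-\phi_3$.
\end{proof}

Consider the largest open set $O\subset\Omega'$ such that $m=0$ a.e. in $O\times(0,T)$, and denote by $W$ its connected component containing $U$. We write $O(\lambda^{-\infty})$ for a quantity which is $O(\lambda^{-k})$ for every $k$ as $\lambda\to\infty$.

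\begin{prop}\label{pprop}
For every compact set $K\subset W$, the operator norm of $1_K\mathcal D_\lambda1_K$ on $L^2(Q')^n$ is $O(\lambda^{-\infty})$.
\end{prop}

\begin{proof}
For $\lambda\geq1$, let $\mathcal F_\lambda$ be a set of $\lambda$-solutions in $W$, bounded in $L^2(0,T;H^1(W))$ uniformly in $\lambda$. Call a set $O\subset W$ good if $\sup_{w\in\mathcal F_\lambda}\|w\|_O=O(\lambda^{-\infty})$. Suppose that $B(y,r)$ is good and $B(y,5r)\subset W$. Lemma \ref{l3b}, with $\tau=k\log\lambda$ and $k$ arbitrary, shows that $B(y,2r)$ is good. Since $W$ is connected, finite chains of balls show that if $U$ is good, then so is every compact subset of $W$.

We apply this first to $\mathcal F_\lambda=\{\mathcal D_\lambda1_Uf:\|f\|_{\Omega'}\leq1\}$. These fields are $\lambda$-solutions in $W$ because $\mu_1=\mu_2$ there. They are bounded by \eqref{en}, and they vanish in $U$ by Proposition \ref{pext}. Therefore
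$$
\|1_U\mathcal D_\lambda^*1_K\|=\|1_K\mathcal D_\lambda1_U\|=O(\lambda^{-\infty}).
$$
We then reverse time and apply the same argument to $\{\mathcal D^*_\lambda1_Kg:\|g\|_{\Omega'}\leq1\}$. This gives $\|1_K\mathcal D_\lambda^*1_K\|=O(\lambda^{-\infty})$.
\end{proof}

\section{Construction of singular solutions}\label{s5}

Fix a real function $\varphi\in\mathcal C_0^\infty(0,T)$ and an orthonormal basis $(E_i)$ of the space of trace free symmetric matrices. In this section $\mu$ is any viscosity satisfying \eqref{ell}, and $\mathcal R_\lambda$ is its solution operator in $\Omega'$. Constants may depend on $n,c_0,\Omega'$ and $\varphi$.

We first describe the flow driven by the force $(\varphi'+\lambda\varphi)v$. Its strain tends to $\varphi Dv$, but for measurable $\mu$ we have no rate of convergence. We recover a rate by using correctors and flux correctors, as in homogenization theory \cite{JKO}.

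\begin{prop}\label{pcor}
There are matrix fields $A^i_\lambda$, $\lambda\geq1$, bounded in $L^2(Q')$ and converging to $\varphi E_i$ in $L^2(Q')$ as $\lambda\to\infty$, such that for all $v\in\Cs(\Omega')$
$$
\Big\|D\mathcal R_\lambda\big((\varphi'+\lambda\varphi)v\big)-\sum_i(Dv:E_i)A_\lambda^i\Big\|_{\Omega'}\leq C\lambda^{-1/2}\|v\|_{W^{3,\infty}}.
$$
\end{prop}

\begin{proof}
Let $F^i=1_{\Omega'}\mu\varphi E_i$, and let $r^i\in X(\R^n)$ solve \eqref{lin} in $\R^n$ with $\ell=\dv F^i$. By \eqref{en},
$$
\lambda^{1/2}\|r^i\|_{\R^n}+\|\nabla r^i\|_{\R^n}\leq C.
$$
Hence $Dr^i\rightharpoonup0$ as $\lambda\to\infty$, and the energy identity yields $c_0\|Dr^i\|_{\R^n}^2\leq-\iint F^i:Dr^i\to0$. We set $A^i_\lambda=\varphi E_i+Dr^i$.

Put $\Xi^i=\Xi[\mu Dr^i+F^i]$. It is bounded in $L^2$, and in $Q'$ it differs from $\mu A^i_\lambda$ by a scalar function times $\Id$. By \eqref{harm}, $r^i-I_\lambda\dv\Xi^i$ is for a.e. $t$ a harmonic element of $H^{-1}(\R^n)$, so it vanishes. Define the skew symmetric matrix fields
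$$
\Theta^i_{kl}=\Delta^{-1}\big(\partial_l(\dv\Xi^i)_k-\partial_k(\dv\Xi^i)_l\big),\qquad\omega^i=I_\lambda\Theta^i.
$$
Then $\dv\Theta^i=\dv\Xi^i$ and $\dv\omega^i=r^i$. Moreover, $\Theta^i$ and $\nabla\omega^i$ are obtained from $\Xi^i$ and $r^i$ respectively by bounded Fourier multipliers. Thus
$$
\|\Theta^i\|_{\R^n}+\lambda\|\omega^i\|_{\R^n}+\lambda^{1/2}\|\nabla\omega^i\|_{\R^n}\leq C.
$$

With $a_i=Dv:E_i$, so that $Dv=\sum_ia_iE_i$, consider
$$
\tilde u=\varphi v+\sum_i\dv(a_i\omega^i)=\varphi v+\sum_i(a_ir^i+\omega^i\nabla a_i).
$$
This field is divergence free because $\omega^i$ is skew symmetric. It is supported in $\operatorname{supp}v\times[0,T]$ and vanishes at $t=0$. By the bounds above,
$$
D\tilde u=\sum_ia_iA^i_\lambda+e,\qquad\|e\|_{\Omega'}\leq C\lambda^{-1/2}\|v\|_{W^{3,\infty}}.
$$
Furthermore,
$$
(\partial_t+\lambda)\tilde u=(\varphi'+\lambda\varphi)v+\dv\Big(\sum_ia_i\Xi^i\Big)+\sum_i(\Theta^i-\Xi^i)\nabla a_i,
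$$
and $\sum_ia_i\Xi^i$ differs from $\mu(D\tilde u-e)$ by a scalar function times $\Id$. Therefore $\tilde u\in X(\Omega')$, and $\tilde u-\mathcal R_\lambda((\varphi'+\lambda\varphi)v)$ solves \eqref{lin} with
$$
\ell=\sum_i(\Theta^i-\Xi^i)\nabla a_i-\dv(\mu e).
$$
We conclude by \eqref{en}.
\end{proof}

Now suppose that $\overline{B_3}\subset\Omega'$, and let $K=\{2^{-1/16}\leq|x|\leq2^{-1/32}\}\subset B_1$. By a \emph{multipole of order $N$} we mean a function
$$
p(x)=|x|^{2-n-N}Y(x/|x|),
$$
where $Y$ is a real spherical harmonic of degree $N\geq1$ with mean square $1$. It is harmonic in $\R^n\setminus\{0\}$. We have $|Y|\leq d_N^{1/2}$, where $d_N\leq CN^{n-2}$ is the dimension of the space of spherical harmonics of degree $N$. Interior estimates on balls of radius $|x|/(2N)$ then give
\begin{equation}\label{pb}
|\partial^\alpha p(x)|\leq CN^{n+4}|x|^{-N},\quad|x|\geq\tfrac12,\ |\alpha|\leq4.
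\end{equation}

\begin{prop}\label{psing}
Let $M\geq2$ be an integer, let $\lambda=2^{M/2}$, and let $p$ be a multipole of order $N\in[M/2,M]$. There is a field $f_p$ supported in $K$, independent of $\mu$ and $\varphi$, with $\|f_p\|_{L^\infty}\leq C\lambda$, such that $u_p=\mathcal R_\lambda((\varphi'+\lambda\varphi)f_p)$ satisfies
\begin{equation}\label{sing}
\Big\|Du_p-\sum_i(\nabla^2p:E_i)A^i_\lambda\Big\|_{\Omega'\setminus B_1}\leq C\lambda^{-1/3}.
\end{equation}
The constant is independent of $M$ and $p$.
\end{prop}

\begin{proof}
The skew symmetric field $(\omega_p)_{kl}=N^{-1}(x_k\partial_lp-x_l\partial_kp)$ satisfies $\dv\omega_p=\nabla p$, because $\Delta p=0$ and $\nabla p$ is homogeneous of degree $1-n-N$. Fix $\chi\in\mathcal C_0^\infty(\{2^{-1/16}<|x|<3\})$ equal to $1$ for $2^{-1/32}\leq|x|\leq2$. Then
$$
v=\dv(\chi\omega_p)=\chi\nabla p+\omega_p\nabla\chi
$$
belongs to $\Cs(\Omega')$. We can write
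$$
v-\nabla(\chi p)=\omega_p\nabla\chi-p\nabla\chi=f_p+g_p,
$$
with $f_p$ supported in $K$ and $g_p$ supported in $\{2\leq|x|\leq3\}$.

We have $|x|^{-N}\leq\lambda^{1/8}$ on $\operatorname{supp}\chi$, and $|x|^{-N}\leq\lambda^{-1}$ for $|x|\geq2$. Also $v=\nabla p$ for $1\leq|x|\leq2$. So \eqref{pb} gives
\begin{gather*}
\|v\|_{W^{3,\infty}}+\|f_p\|_{L^\infty}\leq CM^{n+4}\lambda^{1/8},\\
\|g_p\|_{L^\infty}+\|Dv-\nabla^2p\|_{L^\infty(\Omega'\setminus B_1)}\leq CM^{n+4}\lambda^{-1}.
\end{gather*}
The operator $\mathcal R_\lambda$ annihilates gradients. Hence
$$
u_p=\mathcal R_\lambda((\varphi'+\lambda\varphi)v)-\mathcal R_\lambda((\varphi'+\lambda\varphi)g_p).
$$
By \eqref{en}, the gradient of the second term has norm at most $CM^{n+4}\lambda^{-1/2}$. We apply Proposition \ref{pcor} to the first term. The left side of \eqref{sing} is then at most $CM^{n+4}\lambda^{-3/8}$, which is $O(\lambda^{-1/3})$ since $M=2\log_2\lambda$.
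\end{proof}

\section{Proof of the first uniqueness result}\label{s6}

For a real $\varphi\in\mathcal C_0^\infty(0,T)$, put $m_\varphi(x)=\int_0^Tm(x,t)\varphi(t)^2dt$. Let $\delta=1/100$ and $\kappa=(1-\delta)^{-1/2}>1$. By a \emph{radial test function in $B_R$} we mean $\Psi(x)=g(|x|^2)$, where $g\in\mathcal C^\infty(\R)$ vanishes near $[R^2,\infty)$. The next proposition gives information on $m$ slightly beyond a ball in which it vanishes.

\begin{prop}\label{ploc}
Suppose that $B(y,r)\subset W$ and $\overline{B(y,3r)}\subset\Omega'$. Then every radial test function $\Psi$ in $B_{\kappa r}$ satisfies
\begin{equation}\label{loc}
\int m_\varphi(x)\,(\Delta^2\Psi)(x-y)\,dx=0.
\end{equation}
\end{prop}

\begin{proof}
The change of variables $(x,t)\mapsto((x-y)/r,t/r^2)$ preserves the form of \eqref{lin} and multiplies $\lambda$ by $r^2$. So we may assume that $y=0$ and $r=1$.

\emph{Step 1: moments of high order.} Let $M,\lambda,N,p$ be as in Proposition \ref{psing}. We apply that proposition to $\mu_1$, with correctors $A^i_\lambda$. After reversing time we also apply it to $\mu_2$. This gives \eqref{sing} for $\mathcal R_{2,\lambda}^*((-\varphi'+\lambda\varphi)f_p)$, with correctors $\tilde A^i_\lambda\to\varphi E_i$. Define
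$$
m_\lambda^{ij}(x)=\int_0^Tm\,A^i_\lambda:\tilde A^j_\lambda\,dt.
$$
These functions do not depend on $p$. They vanish in $B_1$, and
\begin{equation}\label{mconv}
m_\lambda^{ij}\to\delta_{ij}m_\varphi\quad\text{in }L^1(\Omega')\text{ as }M\to\infty.
\end{equation}

In \eqref{id} we take $f=(\varphi'+\lambda\varphi)f_p$ and $g=(-\varphi'+\lambda\varphi)f_p$. These sources have norm $O(\lambda^2)$ and are supported in the fixed compact set $K\subset W$. By Proposition \ref{pprop}, the left side of \eqref{id} is $O(\lambda^{-\infty})$. On the right side only $\Omega'\setminus B_1$ contributes, and there $|\nabla^2p|\leq CM^{n+4}$. Hence \eqref{sing} gives
\begin{equation}\label{mom}
\Big|\sum_{i,j}\int_{\Omega'\setminus B_1}m_\lambda^{ij}\,(\nabla^2p:E_i)(\nabla^2p:E_j)\,dx\Big|\leq CM^{n+4}\lambda^{-1/3}\leq C\lambda^{-1/4}.
\end{equation}

\emph{Step 2: averaging over the multipoles.} Let $p_1,\dots,p_{d_N}$ be the multipoles associated with an orthonormal basis of the spherical harmonics of degree $N$, for the normalized measure on the sphere. Put
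$$
T_N^{ij}=\frac1{d_N}\sum_k(\nabla^2p_k:E_i)(\nabla^2p_k:E_j).
$$
The addition formula for spherical harmonics reads
\begin{equation}\label{add}
\frac1{d_N}\sum_kp_k(x)p_k(x')=(|x||x'|)^{2-n-N}P_N\Big(\frac{x\cdot x'}{|x||x'|}\Big),
\end{equation}
where $P_N$ is the polynomial solution of
$$
(1-s^2)P''-(n-1)sP'+N(N+n-2)P=0,\qquad P(1)=1.
$$
Differentiating this equation $l$ times at $s=1$, we find
$$
(2l+n-1)P_N^{(l+1)}(1)=\big(N(N+n-2)-l(l+n-2)\big)P_N^{(l)}(1).
$$
So $P_N^{(l)}(1)$ is a polynomial in $N$ of degree $2l$. We apply $(E_i:\nabla_x^2)(E_j:\nabla^2_{x'})$ to \eqref{add} and set $x'=x$. This shows that
$$
T^{ij}_N(x)=|x|^{-2N}\sum_{l=0}^8N^lc_l^{ij}(x),
$$
with functions $c^{ij}_l\in\mathcal C^\infty(\R^n\setminus\{0\})$ independent of $N$.

For $\psi\in\mathcal C^8([0,1])$ and $|x|\geq1$, define
$$
T^{ij}[\psi](x)=\sum_{l=0}^8c_l^{ij}(x)\big((s\partial_s)^l\psi\big)(|x|^{-2}).
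$$
Then $T^{ij}[s^N]=T_N^{ij}$, and averaging \eqref{mom} gives
\begin{equation}\label{mom2}
\Big|\sum_{i,j}\int_{\Omega'\setminus B_1}m_\lambda^{ij}\,T^{ij}[s^N]\,dx\Big|\leq C2^{-M/8},\quad M/2\leq N\leq M.
\end{equation}
A harmonic function satisfies $\sum_i(\nabla^2p:E_i)^2=|\nabla^2p|^2=\frac14\Delta^2(p^2)$. Together with \eqref{add}, this proves
\begin{equation}\label{tr}
\sum_iT^{ii}[\psi]=\tfrac14\Delta^2\big(|x|^{4-2n}\psi(|x|^{-2})\big),\quad|x|>1,
\end{equation}
for $\psi=s^N$, $N\geq1$. The identity extends to linear combinations of these monomials and to their limits in $\mathcal C^8([0,1])$.

\emph{Step 3: summation over the orders.} Let $\Psi(x)=g(|x|^2)$ be a radial test function in $B_\kappa$. The function $\psi(s)=s^{2-n}g(1/s)$ is smooth on $[0,1]$ and vanishes on $[0,1-\delta]$. It satisfies $|x|^{4-2n}\psi(|x|^{-2})=\Psi(x)$ for $|x|\geq1$. Its Bernstein polynomials are
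$$
\psi_M(s)=\sum_{0\leq k\leq\delta M}\psi\Big(1-\frac kM\Big)\binom Mks^{M-k}(1-s)^k.
$$
The Bernstein polynomials of a smooth function converge to it uniformly together with each derivative \cite[Chapter 10]{DL}. So $\psi_M\to\psi$ in $\mathcal C^8([0,1])$.

Expanding $(1-s)^k$, we can write $\psi_M=\sum_Nb_Ns^N$, where only the orders $(1-\delta)M\leq N\leq M$ occur. Moreover,
$$
\sum_N|b_N|\leq C\sum_{k\leq\delta M}\binom Mk2^k\leq C\Big(\frac2\delta\Big)^{\delta M}(1+\delta)^M\leq C(200e)^{M/100}\leq C2^{M/10}.
$$
It follows from \eqref{mom2} that
$$
\Big|\sum_{i,j}\int_{\Omega'\setminus B_1}m_\lambda^{ij}\,T^{ij}[\psi_M]\,dx\Big|\leq C2^{-M/40}.
$$
As $M\to\infty$, $T^{ij}[\psi_M]\to T^{ij}[\psi]$ uniformly on $\Omega'\setminus B_1$. By \eqref{mconv} and \eqref{tr}, the sum on the left tends to $\frac14\int_{\Omega'\setminus B_1}m_\varphi\Delta^2\Psi$. Since $m_\varphi=0$ in $B_1$, we obtain \eqref{loc}.
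\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
By Proposition \ref{plin} we have $\Lambda_{\mu_1}=\Lambda_{\mu_2}$, so the preceding results apply. We must show that $W=\Omega'$.

Suppose not. Since $\Omega'$ is connected, $\partial W$ meets $\Omega'$. Choose $x_0\in W$ so close to a point of $\partial W\cap\Omega'$ that $\rho=\operatorname{dist}(x_0,\partial W)$ satisfies $\overline{B(x_0,3\rho)}\subset\Omega'$. We may take $x_0=0$. Fix $r\in(\rho/\kappa,\rho)$ and put $R=\kappa r>\rho$. Proposition \ref{ploc} applies to $B(y,r)$ for all $|y|<\rho-r$.

We now argue as in the classical support theorem for spherical means \cite[Chapter I]{He}. Differentiating \eqref{loc} at $y=0$, we see that the distribution $\Delta^2m_\varphi$ annihilates the linear span $\mathcal E$ of all derivatives of radial test functions in $B_R$. If $\Psi=g(|x|^2)$ is such a function, then
$$
x_k\Psi=\partial_k\tilde\Psi,\qquad\tilde\Psi(x)=-\frac12\int_{|x|^2}^\infty g(s)\,ds,
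$$
and $\tilde\Psi$ is again a radial test function in $B_R$. By the Leibniz rule, $\mathcal E$ is therefore stable under multiplication by polynomials. Any $\zeta\in\mathcal C_0^\infty(B_R)$ is a limit in $\mathcal C^4$ of functions $q\Psi$, where $q$ is a polynomial and $\Psi$ is a fixed radial test function equal to $1$ on $\operatorname{supp}\zeta$. Hence $\Delta^2m_\varphi=0$ in $B_R$.

It follows that $m_\varphi$ is real analytic in $B_R$. It vanishes in $B_\rho$, and so in $B_R$. As $\varphi$ is arbitrary, polarization gives $m=0$ a.e. in $B_R\times(0,T)$. Thus $B_R\subset W$, which contradicts $R>\rho$.
\end{proof}

\section{Proof of the second uniqueness result}\label{s7}

We recover the domain from the leading term of the DN map as $\lambda\to\infty$, which does not involve the viscosity. For a domain $\Omega$, let $\mathbb P_\Omega$ be the orthogonal projection of $L^2(\R^n)^n$ onto the closure of $\Cs(\Omega)$.

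\begin{prop}\label{pdom}
Let $B_*\cap\partial\Omega\subset S$, let $v,\tilde v\in\Cs(B_*)$, and let $\varphi\in\mathcal C_0^\infty(0,T)$ be real with $\int\varphi^2=1$. Then
$$
\lim_{\lambda\to\infty}\lambda^{-1}\big\langle\Lambda_\mu(e^{\lambda t}\varphi v),e^{-\lambda t}\varphi\tilde v\big\rangle=\int_\Omega(v-\mathbb P_\Omega v)\cdot\tilde v\,dx.
$$
\end{prop}

\begin{proof}
For $G=e^{\lambda t}\varphi v$ we have $u_G=e^{\lambda t}(\varphi v+w_\lambda)$, where $w_\lambda\in X(\Omega)$ solves \eqref{lin} with $\ell=-(\varphi'+\lambda\varphi)v+\dv(\mu\varphi Dv)$. By \eqref{en}, $\|w_\lambda\|_\Omega+\lambda^{-1/2}\|\nabla w_\lambda\|_\Omega\leq C$. Hence, for $\theta\in\mathcal C_0^\infty(0,T)$ and $z\in\Cs(\Omega\cup B_*)$,
$$
\lambda^{-1}\langle\Lambda_\mu G,e^{-\lambda t}\theta z\rangle=\int_Q\theta\,(\varphi v+w_\lambda)\cdot z+O(\lambda^{-1/2}).
$$
The left side vanishes when $z\in\Cs(\Omega)$. Since $w_\lambda(t)$ lies in the range of $\mathbb P_\Omega$, we deduce that $w_\lambda\rightharpoonup-\varphi\mathbb P_\Omega v$ in $L^2(Q)$. It remains to take $\theta=\varphi$ and $z=\tilde v$.
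\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Put $\mathbb D=\mathbb P_{\Omega_1}-\mathbb P_{\Omega_2}$. Propositions \ref{plin} and \ref{pdom} give
\begin{equation}\label{PP}
\int_{\R^n}\mathbb Dv\cdot\tilde v\,dx=0,\quad v,\tilde v\in\Cs(B_*).
\end{equation}
Let $O$ be a connected component of $\Omega_1\cap\Omega_2$ which meets $B_*$. We claim that $\mathbb Df=0$ in $O$ whenever $f\in L^2(\R^n)^n$ and $\mathbb Df$ is orthogonal to $\Cs(B_*)$. Indeed, $\mathbb Df$ is always divergence free in $\R^n$ and orthogonal to $\Cs(O)$. By \eqref{harm}, it is then harmonic in the connected set $O\cup B_*$. It vanishes in the nonempty open set $B_*\setminus\overline{\Omega_1}$, and the claim follows.

By \eqref{PP}, the claim applies to each $v\in\Cs(B_*)$. Since $\mathbb D$ is self-adjoint, it then applies to each $f$ that vanishes outside $O$. For such $f$ we obtain
\begin{equation}\label{norms}
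\|\mathbb P_{\Omega_1}f\|_{L^2}^2-\|\mathbb P_{\Omega_2}f\|_{L^2}^2=\int_O\mathbb Df\cdot f\,dx=0.
\end{equation}

Suppose that $\Omega_1\neq\Omega_2$. Then $O$ differs from one of the two domains, say $\Omega_2$. There is a point $x_0\in\partial O\cap\Omega_2$, and necessarily $x_0\in\partial\Omega_1$. As $\Omega_1$ is Lipschitz, $x_0$ has an open neighborhood $Z\subset\Omega_2$ such that $Z\cap\Omega_1$ is connected, and hence contained in $O$.

For $\zeta\in\mathcal C_0^\infty(Z)$, take $f=1_{\Omega_1}\nabla\zeta$. Then $\mathbb P_{\Omega_1}f=0$, so $\mathbb P_{\Omega_2}f=0$ by \eqref{norms}. In particular $\partial_lf_k=\partial_kf_l$ in $Z$. Choosing $\zeta=x_k$ near $x_0$, we find that $\partial_l1_{\Omega_1}=0$ near $x_0$ for all $l\neq k$. Since $k$ is arbitrary and $n\geq2$, the function $1_{\Omega_1}$ is a.e. constant near $x_0$. This is impossible at a point of a Lipschitz boundary.

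Therefore $\Omega_1=\Omega_2$. The hypothesis now reduces to \eqref{hyp}, and Theorem \ref{t1} gives $\mu_1=\mu_2$.
\end{proof}

\end{document}
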